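\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Log}{\operatorname{Log}}

\title{Elkies' conjecture on $X_0(N)^*$ for non-squarefree levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_0(N)^*$ be the quotient of $X_0(N)$ by all of its Atkin--Lehner involutions. A conjecture of Elkies predicts that, for large $N$, every rational point of this curve is a cusp or a CM point. For non-squarefree $N$, Hashimoto, Keller and Le Fourn bounded the denominators of the $j$-invariants of the rational points. We prove the conjecture itself for non-squarefree levels, with the explicit threshold $N\geq 10^{100}$. Nothing is assumed about the size of the square factor or the number of prime factors. Along the way, we show that the $j$-invariants have no denominator at all once $N$ has a prime factor larger than $727$.
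\end{abstract}

\maketitle

\section{Introduction}

For a positive integer $N$, let $X_0(N)$ be the modular curve over $\Q$ whose non-cuspidal points are the pairs $(E,C)$ formed by an elliptic curve and a cyclic subgroup of order $N$. Dividing it by the group $\Wcal(N)$ of all Atkin--Lehner involutions gives the star quotient $X_0(N)^*$. A rational point of $X_0(N)^*$ is called \emph{exceptional} if it is neither a cusp nor a CM point. Elkies \cite{Elk} showed that every $\Q$-curve without CM is isogenous to one coming from an exceptional point, and he proposed the following.

\begin{conj}[Elkies]
Only finitely many of the curves $X_0(N)^*$ have an exceptional point.
\end{conj}

The known results descend from Mazur's work on $X_0(p)$ \cite{Maz}. For $N=p^k$ with $k\geq2$, Momose \cite{Mom} obtained integrality of the $j$-invariant. Bilu, Parent and Rebolledo \cite{BP,BPR} then proved the conjecture for these levels by combining integrality with Runge's method and an isogeny theorem. For quadratic $\Q$-curves, Ellenberg \cite{Ell} proved integrality statements, and Le Fourn \cite{LF} carried out the whole strategy over imaginary quadratic fields. For a general non-squarefree level, the best result we know of is due to Hashimoto, Keller and Le Fourn.

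\begin{thm}[{\cite[Theorem 1]{HKL}}]\label{thm:HKL}
Suppose that $N\notin\{99,125,147\}$ is non-squarefree and that $X_0(N)^*$ has positive genus. If $(E,C)$ lifts a non-cuspidal point of $X_0(N)^*(\Q)$, then $(2^2\cdot61^2)^Nj(E)$ is an algebraic integer. So is $j(E)$ itself when $N$ is divisible by the square of a prime outside $\{2,3,5,7,13\}$.
\end{thm}

These authors propose Runge's method as the next step towards the conjecture; this is reported as work in progress in \cite[\S2.1]{ADK}. Our main result settles the non-squarefree case of the conjecture.

\begin{ithm}[cf.\ Theorems \ref{thm:reduction} and \ref{thm:critical}]\label{main}
If $N\geq10^{100}$ is not squarefree, then every rational point of $X_0(N)^*$ is a cusp or a CM point.
\end{ithm}

Two features of the statement make it difficult. The curve $E$ is defined over a field whose degree may be $2^{\omega(N)}$, which is unbounded. Moreover, the square factor of $N$ may be as small as $4$, and then the upper bound for the height given by Runge's method does not beat the lower bound given by the isogeny theorem.

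\begin{cor}\label{cor}
\hspace*{\fill}
\begin{itemize}
\item[$(a)$] If $N\geq 10^{100}$ is not squarefree and $G$ is a subgroup of $\Wcal(N)$, then every rational point of $X_0(N)/G$ is a cusp or a CM point.
\item[$(b)$] The curves $X_0(N)^*$ of non-squarefree level and genus at least $2$ have, all together, finitely many exceptional points.
\item[$(c)$] Let $(E,C)$ lift an exceptional point of $X_0(M)^*$, with $M\geq10^{100}$. For every prime $p\nmid M$, the projective representation of $\operatorname{Gal}(\Qb/\Q)$ on $E[p]$ attached to the $\Q$-curve $E$ preserves no pair of distinct lines. In particular, it is irreducible if $p=2$.
\end{itemize}
\end{cor}

The denominator allowed by Theorem \ref{thm:HKL} is much too large for our argument, so we first remove it.

\begin{ithm}[cf.\ Proposition \ref{prop:integral}]\label{integrality}
Let $N$ be non-squarefree. Suppose that $N$ has a prime factor larger than $727$, or that the product of the primes dividing $N$ exactly once is at least $2\cdot10^5$. If $(E,C)$ lifts a non-cuspidal point of $X_0(N)^*(\Q)$, then $j(E)$ is an algebraic integer.
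\end{ithm}

Extending the method of \cite{HKL} at the prime $2$ would call for the $2$-part of the generalized Ogg conjecture (see \cite{Tors} for recent work on it). Our proof of Theorem \ref{integrality} needs no information on rational torsion.

\begin{rem}
The computations of \cite{HKL} suggest that $63,75,99,125,147$ are the only non-squarefree levels of positive genus with exceptional points. We do not prove this. Our threshold has not been optimized, but the constants in the isogeny theorem keep the method far from that list. Squarefree levels are not treated here.
\end{rem}

Section \ref{sec:overview} outlines the proof and fixes notation. Section \ref{sec:background} describes the local heights of the curves attached to a rational point. Theorem \ref{integrality} is proved in Section \ref{sec:integrality}. In Section \ref{sec:runge} we dispose of all levels except $4M$ and $8M$ with $M$ odd and squarefree, and these are treated in Section \ref{sec:critical}.

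\section{Overview of the strategy}\label{sec:overview}

\subsection{Overview}
The general plan (integrality, Runge's method, isogeny theorem) is that of Bilu and Parent \cite{BP}. A point $(E,C)$ gives a family of isogenous curves $E_d=E/C[d]$ indexed by the divisors of $N$. At each place, the size of $j(E_d)$ as a function of $d$ is governed by a few \emph{peaks}.

To remove the peaks at finite places we use Mazur's method, in the $\ell$-adic analytic form that also appears in \cite{HKL}. The additional input at $2$ is an independence statement modulo $2$ for Hecke translates of the winding element. It is in the spirit of Kamienny's criterion \cite{Kam}, and like Merel \cite{Mer} we prove it with intersection numbers.

At the infinite place there are at most two high peaks, however many prime factors $N$ has. The isogeny theorem forces the heights to be large, and they are nearly independent of $d$. This is not yet a contradiction, but it locates the peaks. Complex conjugation then gives the following.

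\begin{thm}\label{thm:reduction}
Let $N\geq10^{100}$ be non-squarefree, and let $P^*\in X_0(N)^*(\Q)$ be exceptional. Then $N=4M$ or $N=8M$ with $M$ odd and squarefree. Moreover, the lifts of $P^*$ have integral $j$-invariant, and one of them is the point $\tau=\frac12+iy$ for some $y>0$.
\end{thm}

This configuration does occur for CM points. For instance, $\tau=\frac12+i/\sqrt{58}$ gives the rational point of discriminant $-928$ on $X_0(116)^*$. We show that in large level it occurs for no other points.

\begin{thm}\label{thm:critical}
Let $N\geq10^{100}$ be equal to $4M$ or $8M$, with $M$ odd and squarefree. If the point $\tau=\frac12+iy$ of $X_0(N)$ has integral $j$-invariant and rational image in $X_0(N)^*$, then it is a CM point.
\end{thm}

For composite $M$, the proof applies Liouville's inequality to values of modular units. For prime $M$, it applies Runge's method a second time, to an auxiliary curve that does not depend on $M$.

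\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Theorem \ref{main} follows from Theorems \ref{thm:reduction} and \ref{thm:critical}. It implies $(a)$ directly, and $(b)$ by Faltings' theorem \cite{Fal}. In $(c)$, a stable pair $\{A,B\}$ would give a cyclic isogeny $E/A\to E\to E/(B+C)$ of degree $p^2M$ defining an exceptional point of $X_0(p^2M)^*$. For $p=2$, the complement of a stable line is a stable pair.
\end{proof}

\subsection{Notation}
\begin{itemize}
\item $\omega=\omega(N)$ is the number of prime factors of $N$. The group $\Wcal=\Wcal(N)$ consists of the $2^\omega$ elements $w_Q$ with $Q\mid N$ and $\gcd(Q,N/Q)=1$.
\item $\Wcal$ acts on the divisors $d$ of $N$: the element $w_Q$ replaces $v_p(d)$ by $v_p(N/d)$ for each prime $p\mid Q$.
\item The \emph{type} of $d$ at a prime $p$ is $\min(v_p(d),v_p(N/d))$. We also put $\delta(d,d')=dd'/\gcd(d,d')^2=\prod_pp^{|v_p(d)-v_p(d')|}$. Both are $\Wcal$-invariant.
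\item We fix embeddings of $\Qb$ in $\C$ and in each $\Qb_\ell$, with $v_\ell(\ell)=1$ and $|\ell|_\ell=1/\ell$.
\item The point $\tau$ of $X_0(N)$ is the pair $(\C/(\Z+\Z\tau),\langle1/N\rangle)$. We write $\eta$ for Dedekind's function and $\Delta=\eta^{24}$.
\end{itemize}

\section{Background material on modular curves and heights}\label{sec:background}

Let $P=(E,C)$ lift a non-cuspidal point of $X_0(N)^*(\Q)$. For $d\mid N$, put $E_d=E/C[d]$ and $j_d=j(E_d)$. Replacing $P$ by $wP$ replaces $E_d$ by $E_{wd}$. For each $\sigma\in\operatorname{Gal}(\Qb/\Q)$ there is $w_\sigma\in\Wcal$ with $\sigma P=w_\sigma P$. Hence the field of definition $K$ of $P$ has degree at most $2^\omega$, and
\begin{equation}\label{eq:galois}
\sigma(j_d)=j_{w_\sigma d}.
\end{equation}

\subsection{Finite places}
Call a prime $\ell$ \emph{bad} if $|j(E)|_\ell>1$. Potentially good reduction is invariant under isogeny. By \eqref{eq:galois}, all the $j_d$ are therefore algebraic integers if there is no bad prime.

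Let $\ell$ be bad, and let $q_d\in\Qb_\ell$ be the Tate parameter of $E_d$. The \emph{peak} of $\ell$ is the order $d_\ell$ of $C\cap\mu_N$. Dividing a Tate curve by $\mu_n$ multiplies the valuation of its parameter by $n$. Dividing it by a subgroup of order $n$ that meets $\mu_n$ trivially divides this valuation by $n$. So there is $H_\ell>0$ such that
\begin{equation}\label{eq:tate}
\frac1{2\pi}\log|j_d|_\ell=\frac{H_\ell}{\delta(d,d_\ell)}\qquad(d\mid N).
\end{equation}
For $\sigma\in\operatorname{Gal}(\Qb_\ell/\Q_\ell)$ we have $\sigma(q_d)=q_{w_\sigma d}$, and therefore $w_\sigma d_\ell=d_\ell$.

\subsection{The infinite place}
Write $E=\C/\Lambda_1$ and $C[d]=\Lambda_d/\Lambda_1$. A \emph{line} is a one-dimensional $\Q$-subspace $\lambda$ of $\Q\Lambda_1$. If $z$ generates $\lambda\cap\Lambda_d$, put $Y_\lambda(d)=\operatorname{covol}(\Lambda_d)/|z|^2$. Then $y(d)=\max_\lambda Y_\lambda(d)$ is the imaginary part of the point representing $E_d$ in the standard fundamental domain. The \emph{peak} of $\lambda$ is $d_\lambda=[\lambda\cap\Lambda_N:\lambda\cap\Lambda_1]$, and we put $H_\lambda=Y_\lambda(d_\lambda)$.

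\begin{lem}\label{lem:lines}
\hspace*{\fill}
\begin{itemize}
\item[$(a)$] We have $Y_\lambda(d)=H_\lambda/\delta(d,d_\lambda)$, and $Y_\lambda(d)Y_{\lambda'}(d)\leq1$ for $\lambda\neq\lambda'$.
\item[$(b)$] At most two lines satisfy $H_\lambda>N^{1/3}$, and at most six satisfy $H_\lambda>N^{2/7}$.
\end{itemize}
\end{lem}

\begin{proof}
As $C$ is cyclic, $[\lambda\cap\Lambda_d:\lambda\cap\Lambda_1]=\gcd(d,d_\lambda)$. Thus $Y_\lambda(d)=Y_\lambda(1)\gcd(d,d_\lambda)^2/d$, which gives the formula in $(a)$. The inequality holds because independent vectors $z,z'\in\Lambda_d$ satisfy $|zz'|\geq\operatorname{covol}(\Lambda_d)$.

Taking $d=d_\lambda$ gives $H_\lambda H_{\lambda'}\leq\delta(d_\lambda,d_{\lambda'})$. We now argue as in Plotkin's bound for codes. The mutual distances of $n$ points of an interval $[0,k]$ add up to at most $k\lfloor n^2/4\rfloor$. Applying this at each prime, we find that $n$ distinct lines satisfy
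\[
\prod_{i<i'}H_{\lambda_i}H_{\lambda_{i'}}\leq N^{\lfloor n^2/4\rfloor}.
\]
The cases $n=3$ and $n=7$ give $(b)$.
\end{proof}

\subsection{Heights and isogenies}
Let $h_F$ be the stable Faltings height, in Faltings' original normalization. Put
\[
h(d)=\frac6\pi\sum_{w\in\Wcal}\bigl(h_F(E_{wd})+\log2\pi\bigr),\qquad
R(d)=\sum_{w\in\Wcal}\Bigl(y(wd)+\frac1{2\pi}\sum_{\ell\text{ bad}}\log|j_{wd}|_\ell\Bigr).
\]

\begin{lem}\label{lem:heights}
For all $d\mid N$,
\[
0.99R(d)-4\cdot2^\omega\leq h(d)\leq R(d)+2^\omega\qquad\text{and}\qquad|h(d)-h(1)|\leq2^\omega\log N.
\]
\end{lem}

\begin{proof}
By \eqref{eq:galois}, all embeddings of $K$ over a given place of $\Q$ contribute equally to a sum over $\Wcal$. The usual formula for $h_F$ \cite[Proposition 1.1]{Sil} then shows that $h(d)$ is obtained from $R(d)$ by replacing each $y=\operatorname{Im}\tau$ by
\[
-\frac1{2\pi}\log\bigl(|\Delta(\tau)|y^6\bigr)=y-\frac3\pi\log y-\frac{12}\pi\sum_{n\geq1}\log|1-e^{2\pi in\tau}|.
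\]
For $y\geq\sqrt3/2$, the last term is at most $0.02$ in absolute value, and the whole expression lies between $0.99y-4$ and $y+1$. The second assertion holds because an isogeny of degree $n$ changes $h_F$ by at most $\frac12\log n$ \cite{Fal}.
\end{proof}

\begin{thm}[Gaudron--R\'emond {\cite[Th\'eor\`eme 1.4]{GR}}]\label{thm:GR}
Let $E$ and $E'$ be elliptic curves over a number field of degree $D$. If they are isogenous over $\Qb$, there is an isogeny between them over $\Qb$ of degree at most $10^7D^2(\max(h_F(E),985)+4\log D)^2$.
\end{thm}

\section{Proof of integrality}\label{sec:integrality}

In this section $N=p^kM$, where $p$ is prime, $k\in\{2,3\}$, and $M$ is squarefree and prime to $p$. Put $r=2$ if $p$ is odd, and $r=3$ if $p=2$. We suppose given a divisor $M_0$ of $M$, prime to $r$, such that $N_0=pM_0$ satisfies
\begin{equation}\label{eq:hyp}
Q+N_0/Q>729\qquad\text{for all }Q\mid M_0.
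\end{equation}

\begin{prop}\label{prop:integral}
Under these hypotheses, a non-cuspidal point of $X_0(N)^*(\Q)$ has no bad prime.
\end{prop}

\begin{proof}[Proof of Theorem \ref{integrality}]
If $m^2$ divides a level $N'$, then $(E,C)\mapsto(E/C[m],C[N'/m]/C[m])$ induces a map $X_0(N')^*\to X_0(N'/m^2)^*$ preserving isogeny classes \cite[Proposition 2.8]{HKL}. For any prime $p$ whose square divides the level, we can thus go down to a level $p^kM$ as above. The primes that divide the original level exactly once divide $M$.

Suppose that there is a prime factor $m>727$, so that $m\geq733$. If it is a repeated factor, take $p=m$ and $M_0=1$. Otherwise take any $p$, and $M_0=m$. Under the other hypothesis of the theorem, let $M_0$ be the prime-to-$r$ part of $M$; then $N_0\geq\frac43\cdot10^5>729^2/4$. In each case \eqref{eq:hyp} holds.
\end{proof}

\subsection{The winding element modulo $2$}
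Let $X$ be the quotient of $X_0(N_0)$ by the $w_Q$ with $Q\mid M_0$. It has two cusps $0$ and $\infty$, exchanged by $w_{N_0}$, and $e^{2\pi i\tau}$ is a local coordinate at $\infty$. For $x\in\Z[1/r]/\Z$, let $g_x$ be the image in $X_0(N_0)$ of the vertical geodesic from $x$ to $\infty$. It runs from the cusp $0$ to the cusp $\infty$, and $T_rg_x=g_{rx}+\sum_{rx'=x}g_{x'}$. Put
\[
e=(T_r-r-1)g_0\in H_1(X_0(N_0),\Z).
\]
Images in $X$ are denoted by a bar.

\begin{lem}\label{lem:winding}
If $r=2$, the image of $(1+T_2)e$ in $H_1(X,\F_2)$ is nonzero. If $r=3$, the images of $e$ and $T_3e$ are linearly independent.
\end{lem}

\begin{proof}
Let $S_n$ be the set of elements of order $n$ in $\Z[1/r]/\Z$. Modulo $2$, we have $(1+T_2)e=\sum_{x\in S_4}g_x$ if $r=2$. If $r=3$, we have $e=\sum_{x\in S_3}g_x$ and $T_3e=\sum_{x\in S_9}g_x$. So suppose that the cycle $Z=\sum_{x\in S}\bar g_x$ vanishes in $H_1(X,\F_2)$, where $S$ is $S_4$, $S_3$, $S_9$ or $S_3\cup S_9$.

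\emph{Step 1: if $x\neq x'$ have orders $n,n'$ with $nn'\leq729$, then $\bar g_x$ and $\bar g_{x'}$ meet only at the cusps.} Otherwise some matrix $\gamma=\left(\begin{smallmatrix}Qa&b\\N_0c&Qd\end{smallmatrix}\right)$ of determinant $Q\mid M_0$, with $a,b,c,d\in\Z$, maps the vertical geodesic at $x$ to a geodesic meeting the one at $x'$. These two cannot coincide: the cusps of $X$ are distinct, so $\gamma$ would fix $\infty$ and be an integer translation. Hence they cross. Write
\[
\begin{pmatrix}1&-x'\\0&1\end{pmatrix}\gamma\begin{pmatrix}1&x\\0&1\end{pmatrix}=\begin{pmatrix}a'&b'\\c'&d'\end{pmatrix}.
\]
Crossing means that $a'd'>0>b'c'$. Now $nn'a'd'\in Q^2\Z$ and $nn'b'c'\in N_0\Z$, so $Q=a'd'-b'c'\geq(Q^2+N_0)/nn'$. This contradicts \eqref{eq:hyp}.

\emph{Step 2: a symmetry.} For $x=a/n$ in lowest terms, put $x^*=a^*/n$, where $N_0aa^*\equiv-1\pmod n$. The matrix
\[
\begin{pmatrix}N_0a^*&-(1+N_0aa^*)/n\\N_0n&-N_0a\end{pmatrix}
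\]
represents $w_{N_0}$, and it sends $x$ to $\infty$ and $\infty$ to $x^*$. Thus $\bar g_x$ reaches $\infty$ at the angle $2\pi x$, and it leaves $0$ at the angle $2\pi x^*$. Note that $S^*=S=-S$ and that $|S|$ is even.

For $x\notin S$, let $\psi_S(x)\in\F_2$ count the elements of $S$ between $0$ and $x$. This is an even function. Suppose that $x\notin S$ has order at most $81$. Join $\bar g_0$ and $\bar g_x$ by two small circular arcs around the cusps. By Step 1, the resulting loop meets $Z$ only on these arcs, and its intersection number with $Z$ is $\psi_S(x)+\psi_S(x^*)$. Therefore
\[
\psi_S(x)=\psi_S(x^*).
\]

\emph{Step 3: the symmetry is impossible.} We consider numerators up to sign. Recall that $aa^*$ modulo $n$ does not depend on $a$.

Let $S=S_4$. The zeros of $\psi_S$ have numerators $\{1\}$ for $n=8$, and $\{1,3\}$ for $n=16$. So $1^*=1$ modulo $8$, hence also modulo $16$. Then $3^*=5$ modulo $16$, a contradiction.

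Let $S=S_3$ or $S_9$. As $\psi_{S_9}(x)=\psi_{S_3}(3x)$ and $(3x)^*=3x^*$, in both cases $\psi_{S_3}$ is invariant under $x\mapsto x^*$ on $S_9\cup S_{27}$. Its support has numerators $\{4\}$ for $n=9$, and $\{10,11,13\}$ for $n=27$. If $S=S_3\cup S_9$, the support of $\psi_S$ for $n=27$ has numerators $\{4,5,10,11\}$, which reduce to $4,4,1,2$ modulo $9$. In all three cases we get $4^*=4$, hence $1^*=2$, modulo $9$. This forces $10^*=11$, hence $13^*=4$, modulo $27$. But each of the two supports contains exactly one of $4$ and $13$.
\end{proof}

\subsection{Forms of rank zero}
Let $V\subset S_2(\Gamma_0(N_0))$ be the space of forms coming from $X$. Let $f$ run over the newforms of level $N_f\mid N_0$ that are fixed by $w_m$ for each prime $m\mid\gcd(M_0,N_f)$. By Atkin--Lehner theory \cite{AL}, the forms
\[
F(\tau)=\sum_{d\,\mid\,M_0/\gcd(M_0,N_f)}d\,f(d\tau),
\]
together with the forms $F(p\tau)$ when $p\nmid N_f$, are a basis of $V$. Let $\Fcal$ be the set of those $F$ for which $L(f,1)\neq0$. The other basis forms have integral zero along $e$. If $F\in\Fcal$, the Fricke eigenvalue of $f$ is $-1$. Hence $p\mid N_f$, and
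\begin{equation}\label{eq:sign}
F|w_p=-F,\qquad a_{pn}(F)=a_n(F)\quad(n\geq1).
\end{equation}
Let $\Lcal$ be the image of $H_1(X_0(N_0),\Z)$ in $H_1(X,\Z)$. Any correspondence on $X_0(N_0)$ that preserves $V$ acts on $\Lcal$.

\begin{lem}\label{lem:hecke}
There are endomorphisms $B_n$ of $\Lcal$, with $B_1=1$ and $B_r=T_r$, having the following property. If $c_n\in\Q_\ell$ tends to $0$ and $\sum_nc_na_n(F)=0$ for all $F\in\Fcal$, then $\sum_nc_nB_n\bar e=0$ in $\Lcal\otimes\Q_\ell$.
\end{lem}

\begin{proof}
For a prime $m\nmid N_0$, let $T_m$ be the usual Hecke operator. For a prime $m\mid M_0$, define a correspondence $T_m$ by $F|T_m=F|U_m|(1+w_m)+(1-m)F$. Each basis form is an eigenvector of it, with an eigenvalue $t_m$ that we now compute. If $m\mid N_f$, then $U_m$ acts by $-1$, so $t_m=-m-1$. If $m\nmid N_f$, the form is $G+G|w_m$ with $G$ of level $N_0/m$. Since $G|U_m=a_m(f)G-G|w_m$ and $G|w_m|U_m=mG$, we get $t_m=a_m(f)$. In both cases, for $F\in\Fcal$,
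\[
\sum_{i\geq0}a_{m^i}(F)z^i=\frac{1+mz}{1-t_mz+mz^2}.
\]
By multiplicativity and \eqref{eq:sign}, there are thus integer polynomials $B_n$ in the $T_m$ such that $F|B_n=a_n(F)F$ for all $F\in\Fcal$.

The $T_m$ are simultaneously diagonalizable on $H_1(X,\Qb)$, with real eigenvalues. Only the eigenvalue systems of forms in $\Fcal$ occur in $\bar e$. On the component belonging to $F$, the operator $B_n$ acts by $a_n(F)$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:integral}}
Suppose that $\ell$ is bad. Let $F\in\Fcal$. For $x\in X_0(N_0)(\Qb_\ell)$, let $\Log_F(x)$ be the $\ell$-adic abelian logarithm of $[x-\infty]\in J_0(N_0)$ with respect to the differential of $F$.

This differential comes from the abelian variety $A_f$. Since $L(f,1)\neq0$, the group $A_f(\Q)$ is finite, by the theorem of Kolyvagin and Logach\"ev \cite{KL} (see also \cite[Corollary 14.3]{Kato}). So the logarithm vanishes on $J_0(N_0)(\Q)$. As the cusps are rational, we have $\Log_F\circ w_p=-\Log_F$, and $\Log_F\circ w_Q=\Log_F$ for $Q\mid M_0$. The Tate point $(\mathbb G_m/z^\Z,\mu_{N_0})$ lies in the residue disc of the smooth point $\infty$, so $\Log_F$ takes there the value
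\[
I_F(z)=\sum_{n\geq1}a_n(F)\frac{z^n}n.
\]

Change the lift $P$ so that $d_\ell=N$ or $d_\ell=N/p$, and put $q=q_1$. Let $\iota\colon X_0(N)\to X_0(N_0)$ be the forgetful map. Then $\iota(P)$ is the Tate point of parameter $q$. There are two possibilities for $\iota(w_{p^k}P)$.
\begin{itemize}
\item If $d_\ell=N$, it is the image under $w_p$ of the Tate point of parameter $z=q^{p^{k-1}}$. Put $\epsilon=-1$.
\item If $d_\ell=N/p$, it is the Tate point of parameter $z=q_{p^k}=\zeta q^{p^{k-2}}$. Here $\zeta^p=1$, and $\zeta\neq1$ because $C$ is cyclic. Put $\epsilon=1$.
\end{itemize}
For $d\mid M/M_0$, applying $w_d$ to $P$ raises these parameters to the power $d$. The $w_Q$ with $Q\mid M_0$ commute with $\iota$. Since the divisor $\sum_{w\in\Wcal}\iota(wP)$ is rational, we obtain
\begin{equation}\label{eq:relation}
\sum_{d\mid M/M_0}\bigl(I_F(q^d)+\epsilon I_F(z^d)\bigr)=0\qquad(F\in\Fcal).
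\end{equation}

We claim that \eqref{eq:relation} can be written as $\sum_na_n(F)s_n/n=0$, where the $s_n\in\Q_\ell$ do not depend on $F$ and, for some integer $\nu\geq1$,
\begin{equation}\label{eq:sn}
v_\ell(s_n)\geq n\nu,\quad\text{with equality if }p\nmid n.
\end{equation}
First take $s_n=\sum_d(q^{dn}+\epsilon z^{dn})$. Unless $k=2$ and $d_\ell=N/p$, the stabilizer of $d_\ell$ in $\Wcal$ is trivial. Then $q,z\in\Q_\ell$ and $v_\ell(z)>v_\ell(q)$, and the claim holds with $\nu=v_\ell(q)$.

In the remaining case $z=\zeta q$, and the pair $\{q,z\}$ is stable under $\operatorname{Gal}(\Qb_\ell/\Q_\ell)$. If $p$ is odd, then $1+\zeta^n$ is a unit for $p\nmid n$, and the claim holds with $\nu=v_\ell(q)=v_\ell(q+z)\in\Z$. If $p=2$, then $q^2\in\Q_\ell$, and $I_F(q^d)+I_F(-q^d)=I_F(q^{2d})$ by \eqref{eq:sign}. We then take $s_n=\sum_dq^{2dn}$ and $\nu=v_\ell(q^2)$ instead. This proves the claim.

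We conclude with Lemma \ref{lem:hecke} and \eqref{eq:sn}.

\emph{Case $\ell>2$.} Here $v_\ell(s_n/n)>v_\ell(s_1)$ for all $n\geq2$. So $\bar e$ is killed by an endomorphism of $\Lcal\otimes\Z_\ell$ congruent to $1$ modulo $\ell$, and $\bar e=0$.

\emph{Case $\ell=2$ and $p>2$.} Here $v_2(s_2/2)\geq v_2(s_1)$, and $v_2(s_n/n)>v_2(s_1)$ for $n\geq3$. So $\bar e$ or $(1+T_2)\bar e$ lies in $2\Lcal$. In either case $(1+T_2)\bar e\in2\Lcal$.

\emph{Case $\ell=p=2$.} By \eqref{eq:sign}, the relation reads $\sum_{n\text{ odd}}c_na_n(F)=0$ with $c_n=\sum_{i\geq0}s_{2^in}/(2^in)$. For odd $n\geq3$ we have $v_2(c_n)=n\nu$. Divide by whichever of $c_1$ and $c_3$ has the smaller valuation. We find that $\bar e$ and $T_3\bar e$ are dependent in $\Lcal/2\Lcal$.

Each case contradicts Lemma \ref{lem:winding}. \qed

\section{Runge's method and reduction to the levels $4M$ and $8M$}\label{sec:runge}

In this section $N\geq10^{100}$ is non-squarefree and $P$ lifts an exceptional point.

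\begin{lem}\label{lem:omega}
We have $2^\omega\leq N^{1/6}$. Moreover, $\sum_{w\in\Wcal}\delta(wd,d')^{-1}\leq12N^{1/10}$ for all divisors $d,d'$ of $N$.
\end{lem}

\begin{proof}
If $\omega\leq54$, then $64^\omega<10^{98}$. The product of the first $54$ primes exceeds $10^{100}$, and each later prime exceeds $64$. This gives the first bound.

For $p\mid N$, write $k=v_p(N)$ and $a=v_p(d)$, and let $b$ be the type of $d'$ at $p$. Then
\begin{equation}\label{eq:euler}
\sum_{w\in\Wcal}\frac1{\delta(wd,d')}=\prod_{p\mid N}\bigl(p^{-|a-b|}+p^{-|k-a-b|}\bigr).
\end{equation}
The factor at $p$ equals $1+1/p$ if $k=1$, and is at most $2$ otherwise. So it is at most $p^{k/10}\max(1,2p^{-1/5})$. Finally, $\prod_{p<32}2p^{-1/5}<12$.
\end{proof}

\begin{defi}[Sources]
A \emph{source} is a bad prime, or a line $\lambda$ with $H_\lambda>N^{1/3}$. The type of a source $s$ at a prime $p$ is the type of its peak $d_s$.
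\end{defi}

The next statement is our form of Runge's method. The possible types at $p$ correspond to the Galois orbits of cusps of $X_0(p^k)^*$, and the point has to come close to each orbit.

\begin{prop}\label{prop:runge}
Let $p$ be a prime with $k=v_p(N)\geq2$. Every integer $a$ with $0\leq a\leq k/2$ is the type at $p$ of some source.
\end{prop}

\begin{proof}
Put $h=h(1)$. For $w\in\Wcal$, the curves $E_{w\cdot1}$ and $E_{w\cdot N}$ have no CM and are linked by a cyclic isogeny of degree $N$. Every isogeny between them therefore has degree at least $N$. Theorem \ref{thm:GR} gives
\[
\sqrt N\leq10^{7/2}\,2^\omega\bigl(\max(h_F(E_{w\cdot1}),985)+4\omega\bigr).
\]
By Lemma \ref{lem:omega}, both $2^\omega(985+4\omega)$ and $2^\omega\log N$ are less than $10^{-20}\sqrt N$. Hence $2^\omega h_F(E_{w\cdot1})\geq\sqrt N/3163$ for all $w$, and
\[
h\geq\sqrt N/1660.
\]
Lemma \ref{lem:heights} now gives $0.999h\leq R(d)\leq1.011h$ for all $d\mid N$.

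Consider the contribution of the sources,
\[
\Phi(d)=\sum_{s\text{ source}}\ \sum_{w\in\Wcal}\frac{H_s}{\delta(wd,d_s)}.
\]
We compare it with $R(d)$, using \eqref{eq:tate} and Lemma \ref{lem:lines}. At most two sources are lines. If there are two, the smaller of the two values $Y_\lambda(wd)$ is at most $1$. So $\Phi(d)\leq R(d)+2^\omega$. Among the other lines, at most six have $H_\lambda>N^{2/7}$, and these have $H_\lambda\leq N^{1/3}$. By Lemma \ref{lem:omega},
\[
R(d)-\Phi(d)\leq72N^{1/10+1/3}+N^{1/6+2/7}\leq3.3\cdot10^{-5}\sqrt N\leq0.055h.
\]
Therefore
\begin{equation}\label{eq:flat}
0.94h\leq\Phi(d)\leq1.02h\qquad(d\mid N).
\end{equation}

Suppose that no source has type $a$ at $p$. If $a=0$, then \eqref{eq:euler} gives $\Phi(p)=p\,\Phi(1)$. If $a\geq1$, it gives
\[
\Phi(p^{a-1})+\Phi(p^{a+1})=(p+p^{-1})\Phi(p^a)\geq\tfrac52\Phi(p^a).
\]
Both contradict \eqref{eq:flat}.
\end{proof}

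\begin{cor}\label{cor:nobad}
There is no bad prime.
\end{cor}

\begin{proof}
The gonality of $X_0(N)$ is at least $7N/800$ \cite{Abr}. This exceeds $2^\omega$, so $X_0(N)^*$ has positive genus. Suppose that there is a bad prime. By Theorem \ref{thm:HKL}, the bad primes lie in $\{2,61\}$, and the repeated prime factors of $N$ divide $2\cdot3\cdot5\cdot7\cdot13=2730$. There are thus at most four sources, so $v_p(N)\leq7$ for all $p$ by Proposition \ref{prop:runge}. By Theorem \ref{integrality}, $N<2\cdot10^5\cdot2730^7<10^{30}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
By Corollary \ref{cor:nobad}, the $j_d$ are integral and all sources are lines. By Lemma \ref{lem:lines} and Proposition \ref{prop:runge}, there are exactly two sources $\lambda_1,\lambda_2$. At each prime $p$ with $p^2\mid N$, their types are $0$ and $1$ in some order, and $v_p(N)\leq3$.

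Complex conjugation sends $P$ to $wP$ for some $w\in\Wcal$. The lattices attached to $wP$ are rational multiples of the $\Lambda_{wd}$. So there is a map $c\colon z\mapsto\alpha\bar z$ that sends each $\Lambda_d$ to a rational multiple of $\Lambda_{wd}$. Then $Y_{c\lambda}(wd)=Y_\lambda(d)$, so $H_{c\lambda}=H_\lambda$ and $d_{c\lambda}=wd_\lambda$. Thus $c$ permutes the sources and preserves their types. It follows that $c$ fixes $\lambda_1$ and $\lambda_2$, and that $w$ fixes both peaks. At each prime dividing $N$, one of the peaks has type $0$. Hence $w=1$.

The eigenvalues $\pm|\alpha|$ of $c$ are rational, so we may rescale $c$ to be an orthogonal reflection with eigenlines $\lambda_1,\lambda_2$. Comparing covolumes, we get $c\Lambda_d=\Lambda_d$ for all $d$.

Let $p$ be odd. Then $\Lambda_d\otimes\Z_p$ is the direct sum of its two eigenspaces. So the $p$-part of the cyclic group $\Lambda_N/\Lambda_1$ is a direct sum of two groups, of orders $p^{v_p(d_{\lambda_1})}$ and $p^{v_p(d_{\lambda_2})}$. One of them must be trivial and the other the whole group. Both sources therefore have type $0$ at $p$, and $p^2\nmid N$. This shows that $N=4M$ or $8M$ with $M$ odd and squarefree.

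Say that $\lambda_1$ has type $0$ at $2$. Change the lift so that $d_{\lambda_1}=N$, and scale the lattices so that $\lambda_1\cap\Lambda_1=\Z$. Then $\Lambda_1=\Z+\Z\tau$ and $C=\langle1/N\rangle$. The lattice $\Lambda_1$ is stable under $z\mapsto\bar z$, so we may take $\operatorname{Re}\tau\in\{0,\frac12\}$. If $\operatorname{Re}\tau=0$, then $\lambda_2=\Q\tau$ has peak $1$, which has type $0$ at $2$. Hence $\operatorname{Re}\tau=\frac12$.
\end{proof}

\section{Dealing with the levels $4M$ and $8M$}\label{sec:critical}

We now prove Theorem \ref{thm:critical}. Write $N=2^kM$, so that $M>10^{99}$. Let $P$ be the point $\frac12+iy$, and suppose that it has no CM.

\subsection{A modular unit}
The identities between eta quotients used in this section are classical (compare \cite{CN}). They can be checked from the transformation law of $\eta$ and from $q$-expansions. Define a function $t$ and constants $n,\kappa$ by
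\begin{align*}
k=2:&\qquad t=\Bigl(\frac{\eta(\tau)}{\eta(2\tau)}\Bigr)^{24},&&n=2,\quad\kappa=64,\\
k=3:&\qquad t=\Bigl(\frac{\eta(\tau)\eta(4\tau)^2}{\eta(2\tau)^2\eta(8\tau)}\Bigr)^8,&&n=8,\quad\kappa=4.
\end{align*}
Then $t(\tau)\,t(-1/(n\tau))=\kappa^2$. The function $s(\tau)=-t(\tau+\frac12)$ equals
\[
\Bigl(\frac{\eta(2\tau)^2}{\eta(\tau)\eta(4\tau)}\Bigr)^{24}\quad(k=2),\qquad\Bigl(\frac{\eta(2\tau)\eta(4\tau)}{\eta(\tau)\eta(8\tau)}\Bigr)^8\quad(k=3),
\]
and it is a Hauptmodul over $\Q$ for $X_0(2^k)^*$. For $k=2$ we have $(s-16)^3=s\,j(2\tau)$. For $k=3$, the function $f=\Delta(2\tau)/\Delta(4\tau)$ satisfies
\[
(f+16)^3=f\,j(4\tau),\qquad(s+16/s-8)^2=f+4096/f+128.
\]
In both cases, $s$ and $\kappa^2/s$ thus take integral values at points with integral $j$-invariant.

For $d\mid M$, put $t_d=t(idy)=-s(d(\frac12+iy))>0$. Both $t_d$ and $\kappa^2/t_d$ are algebraic integers. Since $s$ is invariant under $w_{2^k}$, every Galois automorphism acts by $t_d\mapsto t_{w_Qd}$ for some $Q\mid M$.

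For $x>0$, put $g(x)=\log(t(ix/\sqrt n)/\kappa)$, so that $g(1/x)=-g(x)$. Put also $A=2\pi/\sqrt n$ and $q=e^{-Ax}$. We have $t=q^{-1}\prod_{i\geq1}(1-q^i)^{c_i}$ with $|c_i|\leq c_1$, where $c_1=24$ if $k=2$ and $c_1=8$ if $k=3$. Hence $g'(x)/A=1+\sum_ic_i\,iq^i/(1-q^i)$. For $x\geq0.99$ we have $q<1/9$ and $c_1q<1$, which gives
\begin{equation}\label{eq:gprime}
\tfrac12c_1q\leq g'(x)/A-1\leq2c_1q,\qquad A<g'(x)<3A\qquad(x\geq0.99).
\end{equation}
In particular, $g$ is strictly increasing on $(0,\infty)$.

Put $\xi=y\sqrt{nM}$, so that $t_d=\kappa\exp g(\xi d/\sqrt M)$. As $P$ has no CM, $\xi\neq1$. Let $\chi=\max(\xi,\xi^{-1})$. There are $m=2^{\omega(M)-1}$ divisors $d<\sqrt M$ of $M$, and $m\leq M^{1/6}$ by Lemma \ref{lem:omega}. For each of them put
\[
\mu_d=g\bigl(\chi\sqrt M/d\bigr)-g\bigl(\chi^{-1}\sqrt M/d\bigr)>0,\qquad u_d=e^{-\mu_d}\in(0,1).
\]
Then $\kappa^2u_d$ equals $t_dt_{M/d}$ if $\xi<1$, and $\kappa^4/(t_dt_{M/d})$ if $\xi>1$. So the $\kappa^2u_d$ are algebraic integers permuted by the Galois group. Their product is at least $1$, whence $\mu_1<9m$. As $\mu_1\geq A(\chi-1)\sqrt M$, we get $\chi<1.01$. Now \eqref{eq:gprime} applies on all the intervals involved, and
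\begin{equation}\label{eq:mu}
\mu_d\leq3\mu_1/d\leq27m/d.
\end{equation}

\subsection{The case where $M$ is composite}
Here $m\geq2$. Let $\ell$ be the least prime factor of $M$. The product of the $\kappa^2(1-u_d)$ is a positive integer, so \eqref{eq:mu} gives
\[
1\leq\kappa^2\bigl(27\kappa^2m/\ell\bigr)^{m-1}.
\]
Hence $\ell\leq27\kappa^4m$. If $\omega(M)\leq7$, this is less than $10^{11}$. So $\ell\leq M^{1/8}$ in all cases.

We now show that $u_\ell^\ell$ is too close to $u_1$. We have
\[
\ell\mu_\ell-\mu_1=\int_{\sqrt M/\chi}^{\chi\sqrt M}\bigl(g'(x/\ell)-g'(x)\bigr)\,dx.
\]
By \eqref{eq:gprime}, the integrand is positive and at most $48A\exp(-2M^{3/8})$, and the interval has length at most $\mu_1/A$. Since $u_1\mu_1<1$, it follows that
\[
0<u_1-u_\ell^\ell\leq u_1(\ell\mu_\ell-\mu_1)\leq48\exp(-2M^{3/8}).
\]
On the other hand, $\kappa^{2\ell}(u_1-u_\ell^\ell)$ is a nonzero algebraic integer of degree at most $2m$. All its conjugates have absolute value at most $\kappa^{2\ell}$. Taking the norm gives
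\[
u_1-u_\ell^\ell\geq\kappa^{-4\ell m}\geq\exp(-17M^{7/24}).
\]
These two bounds are incompatible for $M>10^{99}$.

\subsection{The case where $M$ is prime and $k=3$}
From now on $M$ is prime. For both values of $k$, the numbers $b=t_1t_M$ and $T=t_1+t_M$ are rational integers. From $u_1\neq1$, $\xi>0.99$ and \eqref{eq:gprime}, we get
\begin{equation}\label{eq:bT}
1\leq b\leq\kappa^4,\qquad b\neq\kappa^2,\qquad T>\exp(\sqrt M).
\end{equation}

Let $k=3$. The function $z=\eta(\tau)^4\eta(4\tau)^2/(\eta(2\tau)^2\eta(8\tau)^4)$ is a Hauptmodul over $\Q$ for $X_0(8)$. It satisfies $z\circ w_8=32/z$ and $s=z+32/z+12$. So $\rho=z-32/z$ changes sign under $w_8$, and $\rho^2=s^2-24s+16$. The product $\rho(\tau)\rho(M\tau)$ is therefore a function on $X_0(8M)^*$ defined over $\Q$. Its value at $P$ is a rational number with square
\[
(t_1^2+24t_1+16)(t_M^2+24t_M+16)=(4T+3b+48)^2-8(b-16)^2.
\]
As $b\neq16$, this forces $4T+3b+48\leq8(b-16)^2$, which contradicts \eqref{eq:bT}.

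\subsection{The case where $M$ is prime and $k=2$}
Here we use an auxiliary structure of level $3$. The curve $E_2$ has three $2$-isogenies. Two of them lead to $E_1$ and $E_4$, and $w_4$ exchanges them. The third leads to $\C/(\Z+\Z iy)$. It follows that the point $iy$ has rational image in $X_0(2M)/\langle w_M\rangle$. This point is an isogeny $\phi$ of degree $M$ between two points of $X_0(2)$, at which $t$ takes the values $t_1$ and $t_M$. Each Galois automorphism carries $\phi$ to $\phi$ or to its dual, up to isomorphism.

For a curve $Y^2=X^3+\alpha X^2+\beta X$ with the marked point $(0,0)$, one has $t+64=64\alpha^2/(\alpha^2-4\beta)$. So an ordering of the two other points of order $2$ determines a square root $\rho$ of $t+64$, and reversing the order changes its sign. Next, the Hauptmodul $\varphi=9\eta(\tau)^4\eta(6\tau)^8/(\eta(2\tau)^8\eta(3\tau)^4)$ of $X_0(6)$ satisfies
\[
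(\varphi^2-6\varphi-3)^2=(t+64)\varphi.
\]
Let $\varphi_0,\dots,\varphi_3$ be its values at the four subgroups of order $3$. The numbers $X_i=(\varphi_i^2-6\varphi_i-3)/\rho$ satisfy $X_i^2=\varphi_i$, so they are the roots of
\[
X^4-6X^2-\rho X-3.
\]
(This is Jacobi's multiplier equation of degree $3$.) The roots have sum zero, and the resolvent cubic is $(Y-4)^3-t$. Thus the numbers $x_i=(X_0+X_i)^2-4$, for $i=1,2,3$, are the three cube roots of $t$.

Apply this to the domain of $\phi$. Transport the ordering and the four subgroups by $\phi$, and let $X_i'$ and $x_i'$ be the resulting numbers for its target. A Galois automorphism permutes the four pairs $(X_i,X_i')$, up to a common change of sign and a common exchange of the two coordinates. It therefore permutes the three pairs of algebraic integers $(\gamma_i,\theta_i)$ given by
\[
\gamma_i=(X_0+X_i)(X_0'+X_i'),\qquad\theta_i=x_ix_i'.
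\]
They satisfy
\begin{equation}\label{eq:gamma}
\theta_i^3=b,\qquad\gamma_i^2=16+\theta_i+4(x_i+x_i'),\qquad(\gamma_1\gamma_2\gamma_3)^2=(t_1+64)(t_M+64)>T.
\end{equation}
Let $\theta$ be the real cube root of $b$. By \eqref{eq:bT}, $1\leq\theta\leq256$ and $\theta\neq16$. For a suitable primitive cube root of unity $\zeta$, we can write $x_i=\zeta^ix$ and $x_i'=\zeta^{\pm i}x'$.

\emph{First case: $x_i'=\zeta^{-i}x'$.} The $\theta_i$ are all equal, so they equal $\theta$, and $\theta\in\Z$. Put $c=16+\theta$. By \eqref{eq:gamma}, $\sum\gamma_i^2=3c$ and $\sum\gamma_i^4=3c^2+96\theta$. The elementary symmetric functions $e_1,e_2,e_3$ of the $\gamma_i$ are rational integers, and
\[
e_1(e_1^3-6ce_1-8e_3)=\Bigl(\sum\gamma_i^2\Bigr)^2-2\sum\gamma_i^4=3(\theta-16)^2.
\]
The right-hand side is nonzero and at most $172800$. This bounds both factors on the left, so $|e_3|<10^{16}$. But $e_3^2>T$, which contradicts \eqref{eq:bT}.

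\emph{Second case: $x_i'=\zeta^ix'$.} The $\theta_i$ are the three cube roots of $b$, and $(x_i+x_i')/\theta_i^2$ does not depend on $i$. Write $\gamma_i=a_0+a_1\theta_i+a_2\theta_i^2$. Then $3ba_l=\sum_i\gamma_i\theta_i^{3-l}$ lies in $\Z$ for $l=0,1,2$. Put $U=a_0$, $V=a_1\theta$ and $W=a_2\theta^2$. Comparing the coefficients of $1$ and $\theta_i$ in the formula for $\gamma_i^2$ gives
\begin{equation}\label{eq:UVW}
U^2+2VW=16,\qquad W^2+2UV=\theta.
\end{equation}
Let $\Xi=\max(|U|,|W|)$. By \eqref{eq:UVW}, we have $\Xi\neq0$, so $\Xi\geq1/(3b)$, and also $|V|\leq(256+\Xi^2)/(2\Xi)$. Hence $|\gamma_i|\leq3\Xi+384b$. By \eqref{eq:bT} and \eqref{eq:gamma}, this implies $\Xi>10^{100}$.

Eliminating $V$ from \eqref{eq:UVW} gives $U^3-W^3=16U-\theta W$. As $U^2+UW+W^2\geq\frac34\Xi^2$, we obtain
\[
|U-W|\leq400/\Xi.
\]
If $\theta\in\Z$, then $3b(U-W)\in\Z$, so $U=W$. This gives $(16-\theta)U=0$, which is false.

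Thus $\theta$ has degree $3$, and the number
\[
J=16+\theta+4V^2-UW=16+\theta+(4a_1^2-a_0a_2)\theta^2
\]
is nonzero. By \eqref{eq:UVW}, we have $4V^2UW=(16-U^2)(\theta-W^2)$, and therefore
\[
UWJ=16\theta+(U-W)(16W-\theta U).
\]
As $|UW|\geq\Xi^2/2$, this gives $|J|\leq10^6/\Xi^2$. The two other conjugates of $J$ then have absolute value at most $545$. So the nonzero algebraic integer $9b^2J$ has norm at most $10^{58}/\Xi^2<1$ in absolute value. This contradiction completes the proof of Theorem \ref{thm:critical}, and with it the proof of Theorem \ref{main}. \qed

\end{document}
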